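# The cotangent bundle of a homotopy sphere determines its smooth structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed exact Lagrangian in the cotangent bundle of a homotopy sphere of dimension at least 5 is diffeomorphic to the base. In particular, no exotic sphere of such a dimension, including Milnor's 7-spheres and the exotic Kervaire spheres, has a Lagrangian embedding in $T^*S^n$.

## 1. Introduction

Let $L\subset T^*S^n$ be a closed connected exact Lagrangian, with $n\ge5$. It is a homotopy sphere [A2, Kr]. The best previous restrictions on its smooth structure are as follows.

- Abouzaid [A1] proved that $L$ bounds a parallelizable manifold, that is $L\in bP_{n+1}$, if $n\equiv1\pmod 4$. Ekholm, Kragh and Smith [EKS] extended this to all odd $n$.
- For every $n$, the class of $L$ in $\Theta_n/bP_{n+1}\subset\operatorname{coker}J$ is a multiple of $\eta$. This is due to Abouzaid, Álvarez-Gavela, Courte and Kragh [AACK, AG] and to Porcelli and Smith [PS].

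These results leave open whether $L\in bP_{n+1}$ for even $n$, starting with $n=10$ [AG]. They exclude no element of $bP_{n+1}$, and so say nothing about $\Theta_7=\mathbb Z/28$. We settle both questions.

**Theorem A.** *Let $\Sigma$ be a homotopy sphere of dimension $n\ge5$. Every closed connected exact Lagrangian $L\subset T^*\Sigma$ is diffeomorphic to $\Sigma$.*

**Corollary.** *Two homotopy spheres of dimension at least 5 have symplectomorphic cotangent bundles if and only if they are diffeomorphic.*

We make no claim about $n=4$, or about Hamiltonian isotopy.

The proof uses two further new results, both in homotopy theory. Let $A(*)=K(\mathbb S)$, with unit map $\iota:\pi_n^s\to\pi_nA(*)$.

**Theorem B.** *Let $n\ge5$. A class in $\pi_nBG$ whose image in $\pi_nA(*)$ lies in $\iota(\pi_n^s)$ comes from $\pi_nBO$.*

Equivalently, the Hatcher–Waldhausen map is injective on $\operatorname{coker}J$. Rognes [Ro] computed this map 2-locally in low degrees.

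For a family $E$ of finite spectra over a closed framed manifold $M^{2m}$, the trace pairing of $\operatorname{End}E$ has a natural quadratic refinement in middle degree (§4). Write $\kappa(M,E)\in\mathbb Z/2$ for its Arf invariant.

**Theorem C.** *Let $m\ge3$. If all closed framed $2m$-manifolds have Kervaire invariant zero, then $\kappa(M,E)=0$ for all $M$ and $E$.*

Theorem B lets us extend a generating function for $L$ over a framed manifold bounding $S^n$. The fibrewise critical locus is then a framed filling of $L$. Morse theory for the difference function identifies its surgery obstruction with that of a trace pairing. This vanishes by the twisted signature theorem or by Theorem C.

Several ideas are borrowed. Duality for difference functions is familiar in Legendrian topology [BST], and forms twisted by an involution go back to Browder and Livesay [BL]. The traces in §3 are a form of the cyclotomic trace [BHM]. Section 4 adapts the Jones–Rees treatment of the Kervaire invariant by double covers [JR], and Waldhausen's proof, after Segal, of a Kahn–Priddy theorem for $A$-theory [W3].

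Throughout, "framed" means stably framed and $\otimes$ is the smash product. A family of spectra over $B$ is a functor from the homotopy type of $B$ to the $\infty$-category of spectra. Group actions on spectra are Borel actions.

## 2. Tubes and generating functions

Let $\mathcal P^r_{k,N}$ be the space of codimension zero submanifolds $T\subset\mathbb R^N$ obtained from $\{x_N\le0\}$ by attaching $r$ trivial $k$-handles and applying a compactly supported isotopy. For $r=1$ these are called *tubes*.

Waldhausen defines three stabilizations. One raises $N$, one raises both $N$ and $k$, and one attaches a further trivial handle. Let $\mathcal P$ be the limit. The quotient $T/\{x_N\ll0\}$ is a wedge of $r$ spheres of dimension $k$, so there is a map $\mathcal P\to BGL(\mathbb S)$. On tubes it factors through $BGL_1(\mathbb S)=BG$. Recall that $BGL(\mathbb S)^+$ is a component of $A(*)$ and that $\iota$ is induced by $B\Sigma_\infty\to BGL(\mathbb S)$.

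We use the following published results.

**(K)** [W1, W2] For $n>0$, the map $\pi_n\mathcal P^+\to\pi_nA(*)$ is injective, with image $\iota(\pi_n^s)$. The trace $\pi_nA(*)\to\pi_n^s$ is left inverse to $\iota$.

**(Tr)** [BW, Sc] For $n\ge3$, the composite $\pi_{n-1}^s=\pi_nBG\to\pi_nA(*)\to\pi_n^s$ is multiplication by $\eta$.

**(GF)** [ACGK, Theorem E; see also AG, §2.3] Every closed exact Lagrangian $L\subset T^*S^n$ has a generating function of tube type. After a fibrewise change of coordinates, this is a function $f:S^n\times\mathbb R^N\to\mathbb R$, equal to $x_N$ outside a compact set, with these properties:

- $0$ is a fibrewise regular value, and the sets $\{f_b\le0\}$ are tubes;
- in $\{f\le0\}$ the fibrewise critical locus is cut out transversely, and $(b,x)\mapsto(b,\partial_bf)$ maps it diffeomorphically onto $L$.

One may add to $f$ a family $Q_b$ of nondegenerate quadratic forms in new variables and cut off at infinity [ACGK, §§3–4]. The result is another generating function of tube type for $L$. Its spherical fibration is changed by the sphere bundle of the negative eigenspaces of $Q$. The forms $\pm y^2$ realize the first two stabilizations.

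Let $R_n\subset\pi_nBG=\pi_{n-1}SG$ be the preimage of $\iota(\pi_n^s)$. By (K), it contains the spherical fibration of every tube bundle over $S^n$. In particular $\operatorname{im}J\subset R_n$.

## 3. Proof of Theorem B

Fix a prime $p$. We construct an operation that kills $R_n$ and is injective on the cokernel-of-$J$ summand.

### 3.1. An operation that kills $R_n$

Let $\nu=p^j$ with $j\ge2$, and let $g$ generate the cyclic group $C_\nu$. The circle $\mathbb T$ acts on $BC_\nu$, making it a principal bundle over $\mathbb{CP}^\infty$ whose orbits represent $g$.

On the homotopy groups of a $\mathbb T$-spectrum, let $d$ be the action of the Lie framed class
$$[\mathbb T]=(\eta,1)\in\pi_1^s(\mathbb T_+)=\pi_1^s\oplus\pi_0^s .$$
In degree $i\ge2$ it is induced by an unstable map $S^{i+1}\to\mathbb T_+\wedge S^i$, so it depends only on the underlying pointed $\mathbb T$-space. Inverting the action replaces $d$ by $-d$.

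By the Segal conjecture [Ca], the norm and inflation maps give a $p$-adic equivalence
$$\Sigma^\infty_+BC_\nu\ \oplus\ \mathbb S^{BC_{\nu/p}}\longrightarrow\mathbb S^{BC_\nu}.\tag{1}$$
It is $\mathbb T$-equivariant by naturality. Let $P_\nu:SG\to\Omega^\infty\mathbb S^{BC_\nu}$ be the power operation $u\mapsto u^{\otimes\nu}$, and let $\tilde\theta_\nu$ be its first component in (1). Collapsing $BC_\nu$ to a point gives
$$\theta_\nu:SG_{(p)}\longrightarrow (Q_0S^0)_{(p)} .$$

**Lemma 1.** *If $x\in R_n$, then $(\theta_\nu)_*x=0$ for all large $\nu$.*

*Proof.* For a family $E$ of finite spectra over $B$, let $F_\nu(E)\in\pi^0(B\times BC_\nu)$ be the trace of $g$ on $E^{\otimes\nu}$, taken in families of spectra with $C_\nu$-action. Let $F_1(E)$ be the trace of the identity of $E$, pulled back from $B$.

Suppose $E=\bigoplus_{i\in I}E_i$, where $I$ is a locally constant family of finite sets. Then $g$ permutes the summands of $E^{\otimes\nu}$, which are indexed by $I^\nu$. Only the fixed indices contribute to the trace. So $F_\nu(E)$ is the sum, in the sense of transfer, of the $F_\nu(E_i)$.

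Hence $F_\nu-F_1$ is unchanged by $E\mapsto E\oplus\mathbb S$ and vanishes on families of finite sets. It therefore defines a homomorphism
$$\pi_n^s\big(BGL(\mathbb S)^+\big)=\operatorname{colim}_r\pi_n^s\big(BGL_r(\mathbb S)\big)\longrightarrow\pi_n\mathbb S^{BC_\nu}$$
that kills the image of $\pi_n^s(B\Sigma_\infty^+)$. If $E_x$ is the family over $S^n$ classified by $x\in R_n$, it follows that $F_\nu(E_x)=F_1(E_x)$. In particular the first component of $F_\nu(E_x)$ in (1) is zero.

We now compute this trace directly. The trace of an automorphism $\varphi$ of an invertible object $\mathcal L$ is the product of the unit $\varphi$ with $\dim\mathcal L=\eta\cdot[\mathcal L]$, where $[\mathcal L]$ is the class in the Picard spectrum (compare [Sc]). Take $\mathcal L=E_x^{\otimes\nu}$ over $S^n\times BC_\nu$, with $\varphi=g$ its monodromy around the $\mathbb T$-orbits. Up to sign, the two factors are the two components of $d[\mathcal L]$. Under
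$$\pi_n\operatorname{Map}(BC_\nu,BG)=\pi_{n-1}\operatorname{Map}(BC_\nu,G),$$
the class $[\mathcal L]$ is $P_\nu x$. So the reduced class of $F_\nu(E_x)$ is $\pm dP_\nu x$, and we conclude that $d\tilde\theta_\nu x=0$.

On $\Sigma_+^\infty BC_\nu$, the operator $d$ is the projection to $\mathbb{CP}^\infty$ followed by the circle transfer. The transfers give a $p$-adic equivalence
$$\Sigma\Sigma^\infty_+\mathbb{CP}^\infty\simeq\operatorname{holim}_\nu\Sigma^\infty_+BC_\nu$$
[BHM, §5]. The groups $\pi^s_i(BC_{\nu+})$ are finite for $i>0$, so there is no $\lim^1$ term. Thus, for large $\nu$, the transfer is injective on the finite group of $p$-power torsion in $\pi^s_{n-1}(\mathbb{CP}^\infty_+)$. The projection of $\tilde\theta_\nu x$ lies in that group, so it vanishes. Collapsing $\mathbb{CP}^\infty$ gives $\theta_\nu x=0$. ∎

### 3.2. The operation on the cokernel of $J$

Localize all spaces at $p$, and let $V$ be an elementary abelian $p$-group. For $u$ in the $p$-completed Burnside ring of $V$ and $H\le V$, let $u_H\in\mathbb Z_p$ be the number of $H$-fixed points. These *marks* determine $u$. By the Segal conjecture, $[BV,SG]$ is the multiplicative group of those $u$ with $u_1=1$. Put
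$$U=\{u\in[BV,SG] : u_H=1\text{ for all cyclic }H\}.$$
The cyclic marks are the character values of $u$. By the Atiyah–Segal theorem, $U$ is therefore the kernel of the unit map to $K$-theory, or to $KO$-theory if $p=2$.

We recall the classical splittings [MM, Ch. 5; Ma, Ch. V].

- For $p$ odd, $\mathrm{Cok}$ is the fibre of a split map $SG\to J_p$ lifting the unit $SG\to BU_\otimes$. Here $J_p$ is the fibre of a self-map of $BU_\otimes$, and $\operatorname{im}J$ maps onto $\pi_*J_p$.
- For $p=2$, $\mathrm{Cok}$ is the fibre of a split map $e:G/O\to BSO_\otimes$. On $SG$, the map $e$ is, up to inversion, the $BSO_\otimes$-component of the unit. The space $\mathrm{Cok}$ is simply connected, and $\mathrm{Cok}\to G/O$ lifts to $SG$.

In both cases we obtain maps $i:\mathrm{Cok}\to SG$ and $\rho:SG\to\mathrm{Cok}$ with $\rho i\simeq\mathrm{id}$. For $p=2$ we choose $\rho$ to factor through $G/O$.

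**Lemma 2.** *We have $U=U_{\rm tors}\cdot i_*[BV,\mathrm{Cok}]$, and $\rho_*$ is constant on cosets of $U_{\rm tors}$.*

*Proof.* For $p$ odd, $K^{-1}(BV)=0$ gives $U=i_*[BV,\mathrm{Cok}]$. This group is torsion-free because all marks are $1$ modulo $p$.

Let $p=2$. The description of $e$ shows that $i_*[BV,\mathrm{Cok}]\subset U$, and that the two agree modulo the image of $[BV,SO]$. That group is killed by 2, by the Atiyah–Segal theorem. This proves the first claim.

For the second, it suffices to show that an element $t$ with all marks $\pm1$ comes from $[BV,O]$. The units $-1$ and $1-[V/K]$, for $K$ of index two, do come from $[BV,O]$: they are reflections in one-dimensional representations. Multiplying by them, we may assume $t_H=1$ whenever $[V:H]\le2$.

If $H\subset H'$ has index four, with intermediate subgroups $H_1,H_2,H_3$, then counting orbits gives
$$t_H+t_{H_1}+t_{H_2}+t_{H_3}\equiv0\pmod4 .$$
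Downward induction on $H$ gives $t=1$. ∎

**Lemma 3.** *The self-map $\Psi=\rho\circ(1+\theta_\nu)\circ i$ of $\mathrm{Cok}$ is a homotopy equivalence.*

*Proof.* On Burnside rings, (1) separates the $C_\nu$-free part of a $V\times C_\nu$-set from the rest. So $\theta_\nu$ sends a $V$-set $X$ to $(X^\nu- X^{\nu/p})/C_\nu$.

For a $C_\nu$-free set $Y$, the number $\nu\,|(Y/C_\nu)^H|$ is the sum, over homomorphisms $\chi:H\to C_\nu$, of the number of points fixed by the graph of $\chi$. Each $\chi$ has image in $C_p$. Hence
$$\theta_\nu(u)_H=\frac1\nu\Big(u_H^{\nu}+\sum_{\chi\ne1}u_{\ker\chi}^{\nu/p}-|H|\,u_H^{\nu/p}\Big).\tag{2}$$
Power operations are polynomial, so (2) holds for virtual $V$-sets. By continuity it holds on $[BV,SG]$.

By (2), the map $1+\theta_\nu$ preserves $U$ and is constant on cosets of $U_{\rm tors}$. Use the coordinates $\ell_H=\log u_H$ to identify $U/U_{\rm tors}$ with a compact subgroup $\Lambda\subset\prod_H 2p\,\mathbb Z_p$. Let $\bar\theta:\Lambda\to\Lambda$ be the induced map.

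Suppose $\ell$ and $\ell'$ agree on all proper subgroups of a noncyclic $H$. Then
$$\theta_\nu(u)_H-\theta_\nu(u')_H=\frac{e^{\nu\ell_H}-e^{\nu\ell'_H}}{\nu}-\frac{|H|}{p}\cdot\frac{e^{\nu\ell_H/p}-e^{\nu\ell'_H/p}}{\nu/p}.$$
Both fractions involving exponentials have the same valuation as $\ell_H-\ell'_H$, and $p$ divides $|H|/p$. Since $\log$ is an isometry on $1+2p\,\mathbb Z_p$,
$$|\bar\theta(\ell)_H-\bar\theta(\ell')_H|_p=|\ell_H-\ell'_H|_p.\tag{3}$$
For cyclic $H$, both sides of (3) are zero.

Order the subgroups by size. Let $I_H\subset\mathbb Z_p$ be the group of $H$-coordinates of those elements of $\Lambda$ whose earlier coordinates vanish. When the earlier coordinates are fixed, (3) says that $\bar\theta$ maps one coset of $I_H$ isometrically into another. By compactness this map is onto. Solving one coordinate at a time shows that $\bar\theta$ is surjective. By Lemma 2, $\Psi_*$ is then surjective on $[BV,\mathrm{Cok}]$ for every $V$.

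The mod $p$ cohomology of symmetric groups is detected on elementary abelian subgroups [Q1, §3]. So maps from the spaces $BV$ detect the cohomology of $SG\simeq B\Sigma_\infty^+$, and of its retract $\mathrm{Cok}$. Thus $\Psi^*$ is injective on $H^*(\mathrm{Cok};\mathbb F_p)$, and hence bijective by finite type. As $\mathrm{Cok}$ is a simple space whose homotopy groups are finite $p$-groups, $\Psi$ is an equivalence. ∎

### 3.3. End of the proof

Let $x\in R_n$ be $p$-primary. We first show that its image in $\pi_{n-1}KO$ is zero. Only $p=2$ and $n\equiv2,3\pmod8$ need an argument.

By (K) and (Tr), the image of $x$ in $\pi_nA(*)$ is $\iota(\eta x)$. Linearization $A(*)\to K(\mathbb Z)$ kills $\pi_nBG$, so $\eta x$ maps to zero in $K_n(\mathbb Z)$. Suppose $x$ is nonzero in $\pi_{n-1}KO$.

- If $n\equiv2\pmod 8$, then $\eta x$ is nonzero in $\pi_nKO$. This is impossible, because the unit of $KO$ factors through $K(\mathbb Z)$.
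- If $n\equiv3\pmod 8$, then $\eta x$ has real $e$-invariant $1/2$. Indeed, in the fibre of $\psi^3-1$ on $KO_{(2)}$, multiplication by $\eta$ embeds $\pi_{n-1}=\mathbb Z/2$ in $\pi_n=\mathbb Z/8$ (see [Ad]). This is impossible, because the $e$-invariant factors through $K_n(\mathbb Z)$ [Q2].

The splittings of §3.2 now give $x=i_*c+y$ with $y\in\operatorname{im}J$. Then $i_*c\in R_n$. Lemma 1 gives $\Psi_*c=0$ for large $\nu$, and Lemma 3 gives $c=0$. This proves Theorem B. ∎

## 4. The Arf invariant of an endomorphism spectrum

Fix $m\ge3$. From now on $H=H\mathbb F_2$, and cohomology is mod 2 unless stated otherwise.

### 4.1. Quadratic forms

Put $\mathcal Q(X)=(X\otimes X)^{h\Sigma_2}$. A *structure* on a spectrum $X$ is an element $\phi\in\pi_{2m}\mathcal Q(X)$. Its underlying map $S^{2m}\to X\otimes X$ gives a pairing $\langle\,,\rangle$ on $H^m(X)$, with any field coefficients.

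For $X$ bounded below, the Tate diagonal identifies $(X\otimes X)^{t\Sigma_2}$ with $X^\wedge_2$ [NS, Theorem III.1.7]. Hence
$$\pi_{2m}\mathcal Q(\Sigma^mH)=\pi_{2m}(\Sigma^mH\otimes\Sigma^mH)_{h\Sigma_2}=\mathbb Z/2 .$$
For $a\in H^m(X)$ put $q(a)=\mathcal Q(a)\phi\in\mathbb Z/2$. The splitting $\mathcal Q(X\oplus X)=\mathcal QX\oplus\mathcal QX\oplus(X\otimes X)$ gives
$$q(a+b)=q(a)+q(b)+\langle a,b\rangle .$$

For a compact framed manifold $M^{2m}$, the diagonal carries the fundamental class to a structure $\phi_M$ on $\Sigma^\infty M/\partial M$. Its form $q_M$ factors through $\pi^s_{2m}K(\mathbb Z/2,m)=\mathbb Z/2$ by a universal homomorphism, which is nonzero because $q_{S^m\times S^m}\neq 0$. So $q_M$ is the Kervaire form [Br].

**Lemma 4.** *Consider a pushout square of finite spectra*
$$\begin{array}{ccc}X''&\to&X\\ \downarrow&&\downarrow{\scriptstyle i}\\ X_0&\xrightarrow{\,j\,}&X'.\end{array}$$
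*Let $\phi,\phi_0$ be structures on $X,X_0$ with nondegenerate pairings on $H^m$, and suppose $i_*\phi=j_*\phi_0$. Suppose there is a perfect pairing between $H^m(X')$ and $H^m(X'')$ for which $i^*$ and $j^*$ are adjoint to the two restrictions to $X''$. Then $\phi$ and $\phi_0$ have the same Arf invariant. With real coefficients and $m$ even, they have the same signature.*

*Proof.* Give $H^m(X)\oplus H^m(X_0)$ the difference form. By Mayer–Vietoris and adjointness, the image of $(i^*,j^*)$ is its own annihilator. The difference of the quadratic forms vanishes on it because $i_*\phi=j_*\phi_0$. ∎

### 4.2. The invariant $\kappa$

For a finite spectrum $E$, let $\operatorname{End}E=E\otimes E^\vee$. Define
$$\phi_E:\mathbb S\to\mathcal Q(\operatorname{End}E)$$
by squaring the coevaluation and then interchanging the two copies of $E^\vee$. This construction is natural in $E$, multiplicative, and compatible with symmetric monoidal functors. It encodes the pairing $\operatorname{tr}(ab)$.

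For a family $E$ over a closed framed $M^{2m}$, put $X(E)=\operatorname{colim}_M\operatorname{End}E$, with structure
$$S^{2m}\xrightarrow{[M]}\Sigma^\infty_+M\xrightarrow{\ \phi_E\ }\mathcal Q(X(E)).$$
By Atiyah duality its underlying map is a duality. Let $\kappa(M,E)$ be the Arf invariant of its quadratic form. Thus $\kappa(M,\mathbb S)$ is the Kervaire invariant of $M$.

**Lemma 5.** *The invariant $\kappa$ is a framed bordism invariant of $(M,E)$, and is additive in cofibre sequences $E'\to E\to E''$.*

*Proof.* If $(M,E)$ bounds, the classes that extend over the bordism form a Lagrangian subspace, by Lefschetz duality. The form $q$ vanishes on it because $[M]$ becomes zero in the bordism.

For additivity, regard $E$ as a dualizable filtered spectrum, with $E'$ in weight 0 and $E''$ in weight 1. Then $X=X(E)$ is filtered in weights $-1,0,1$, with $\operatorname{gr}_0X=X(E')\oplus X(E'')$. Its structure lifts to filtration zero. It pairs $\operatorname{gr}_jX$ perfectly with $\operatorname{gr}_{-j}X$, and hence $F_0X$ perfectly with $X'=X/F_{-1}X$.

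Since $F_0(X'\otimes X')=\operatorname{gr}_0X\otimes\operatorname{gr}_0X$, the image of the structure in $\mathcal Q(X')$ comes from a structure on $\operatorname{gr}_0X$. We can compute the latter on the associated graded object $E'\oplus E''$. The cross terms in $\phi_{E'\oplus E''}$ have weights $(1,-1)$ and $(-1,1)$, so what remains is $\phi_{E'}+\phi_{E''}$. Apply Lemma 4 with $X''=F_0X$. ∎

### 4.3. Free involutions

Let $C=\mathbb Z/2$. For a finite group, call a spectrum with an action *perfect* if it lies in the thick subcategory generated by the spherical group ring.

**Proposition 6.** *Assume that all closed framed $2m$-manifolds have Kervaire invariant zero. If $E$ is a family of perfect $C$-spectra over $M$, then $\kappa(M,E)=0$.*

*Proof.* Let $\lambda$ be the sign representation, and put $E_0=E_{hC}$ and $E_1=(E\otimes S^\lambda)_{hC}$. The cofibre sequence $C_+\to S^0\to S^\lambda$ gives $E\to E_0\to E_1$. By Lemma 5, it suffices to show $\kappa(M,E_0)=\kappa(M,E_1)$.

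*Step 1: equivariant structures.* Let $\Gamma=C\times C$, with diagonal subgroup $\Delta$. Let $P=\Sigma^\infty_+BC$, and let $s\in H^1(BC)$ be the generator.

For a $\Gamma$-spectrum $X$, let $(g,h)$ act on $X\otimes X$ by $(g,h)\otimes(h,g)$. Together with the swap, this is an action of $\Gamma\rtimes\Sigma_2$. Put
$$\mathcal Q_\Gamma(X)=\big((X\otimes X)_{h\Gamma}\big)^{h\Sigma_2}.$$
This maps naturally to $\mathcal Q(X_{h\Gamma})$. For the trivial action it equals $\mathcal Q(X\otimes P)$.

The Tate diagonal is $\Delta$-equivariant, so it induces
$$X_{h\Delta}\to\big((X\otimes X)_{h\Gamma}\big)^{t\Sigma_2}.$$
We claim this is a 2-completion when $X$ is bounded below. For trivial actions it is the Tate diagonal of $X\otimes P$, so the claim holds. In general, both sides are exact in $X$, because the cross terms are $\Sigma_2$-induced. Both commute with Postnikov limits, and the target is 2-complete [NS, §I.2]. The homotopy groups of $X/2$ are $(\mathbb Z/4)[\Gamma]$-modules, so they have finite filtrations by trivial modules. The claim follows.

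We obtain a natural exact sequence
$$\pi_{2m}(X\otimes X)_{h(\Gamma\rtimes\Sigma_2)}\to\pi_{2m}\mathcal Q_\Gamma(X)\xrightarrow{\ \ell\ }\pi_{2m}(X_{h\Delta})^\wedge_2 .\tag{4}$$

*Step 2: lifting the structures.* Since $E$ is perfect, its coevaluation is canonically the norm of a class $c_E:\mathbb S\to(E\otimes E^\vee)_{hC}$. The image of $c_E$ in $E_{hC}\otimes(E^\vee)_{hC}$ is a duality, since the induced map $(E_{hC})^\vee=(E^\vee)^{hC}\to(E^\vee)_{hC}$ is inverse to the norm.

Let $X=X(E)$, with $\Gamma$ acting through the two factors of $\operatorname{End}E$. It is a perfect $\Gamma$-spectrum, and $X_{h\Gamma}=X(E_0)$. Square $c_E$, interchange the copies of $E^\vee$, and evaluate on $[M]$. This gives a class
$$\tilde\phi\in\pi_{2m}\mathcal Q_\Gamma(X)$$
lifting the structure on $X(E_0)$.

Let $T=\operatorname{End}S^\lambda$, a zero-dimensional sphere with $\Gamma$-action. Squaring the equivariant coevaluation of $S^\lambda$ and interchanging gives a $\Gamma\rtimes\Sigma_2$-equivalence $t:\mathbb S\to T\otimes T$. By multiplicativity, $t\tilde\phi\in\pi_{2m}\mathcal Q_\Gamma(X\otimes T)$ lifts the structure on $(X\otimes T)_{h\Gamma}=X(E_1)$.

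*Step 3: comparing the forms.* The Thom equivalence $H\otimes T\simeq H$ lets us regard the forms $q_0,q_1$ of $E_0,E_1$ as forms on the same space $H^m(X_{h\Gamma})$. A class $a$ in this space is a $\Gamma$-map $X\to\Sigma^mH$. By Step 2, $q_j(a)=\gamma_j(a_*\tilde\phi)$ for homomorphisms
$$\gamma_0,\gamma_1:\pi_{2m}\mathcal Q_\Gamma(\Sigma^mH)\to\mathbb Z/2$$
that do not depend on $M$ or $E$.

For $\Sigma^mH$, both outer groups in (4) are $\mathbb Z/2$. Both $\gamma_j$ are nonzero on the left one, because $t$ and the Thom equivalence are isomorphisms on the bottom homotopy group. So $\gamma_1-\gamma_0=\alpha\ell$ for a constant $\alpha\in\mathbb Z/2$ depending only on $m$. Explicitly,
$$q_1(a)=q_0(a)+\alpha\,(a\,s^m)[\ell\tilde\phi].\tag{5}$$
If $\alpha=0$ we are done. Assume from now on that $\alpha=1$.

*Step 4: consequences for manifolds.* Let $M'$ be any closed framed $2m$-manifold and $x\in H^1(M')$. Apply (5) to the fibrewise suspension spectrum of the double cover $\tilde M'$ classified by $x$. Here $q_0=q_{M'}$. The class $\ell\tilde\phi$ is represented by the diagonal $M'\subset(\tilde M'\times_{M'}\tilde M')/\Delta$, so
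$$q_1=q_{M'}+\langle-,x^m\rangle .$$

Also $E_1=S^\zeta$, where $\zeta$ is the line bundle with $w_1=x$. Identify $\operatorname{End}S^\zeta$ with $\mathbb S$ by evaluation. Then $\phi_{S^\zeta}\in\pi^0(M'\times B\Sigma_2)$ is the equivariant trace of the swap on $S^{-\zeta}\otimes S^{-\zeta}$. The trace of a linear automorphism $g$ of a representation sphere is the unit $J(-g)$. The swap acts by $1\oplus(-1)$ on the invariant and anti-invariant copies of $\zeta$. So $\phi_{S^\zeta}=J(-1_\zeta)$, pulled back from $M'$.

Hence $q_1$ is the Kervaire form of $M'$ with its framing changed by reflection in $\zeta$. Both Arf invariants vanish by hypothesis. Since
$$\operatorname{Arf}(q+\langle-,b\rangle)=\operatorname{Arf}(q)+q(b),\tag{6}$$
we get $q_{M'}(x^m)=0$. Apply this conclusion to a second class $y$, using both the old and the new framing. We obtain
$$q_{M'}(x^m)=0,\qquad x^my^m[M']=0\tag{7}$$
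for every closed framed $M'$ and all $x,y\in H^1(M')$.

*Step 5: conclusion.* Let $Y=\Sigma^\infty_+\Gamma/\Delta$, so that $Y_{h\Gamma}=P$. The norm of $\tilde\phi$ has as its underlying map the duality on $X(E)$. Since $X$ is perfect, $u\mapsto(1\otimes u)\tilde\phi$ is a bijection from homotopy classes of $\Gamma$-maps $X\to Y$ to
$$\pi_{2m}(X\otimes Y)_{h\Gamma}=\pi_{2m}X_{h\Delta}.$$
Choose $u$ whose image is congruent to $\ell\tilde\phi$ modulo 2, and put $b=(u_{h\Gamma})^*s^m$. Then (5) reads $q_1=q_0+\langle-,b\rangle$. By (6), it remains to show $q_0(b)=0$.

Now $q_0(b)$ is the value on $u_*\tilde\phi$ of the homomorphism
$$\pi_{2m}\mathcal Q_\Gamma(Y)\to\pi_{2m}\mathcal Q(P)\xrightarrow{\ \mathcal Q(s^m)\ }\mathbb Z/2 .\tag{8}$$
We show that (8) is zero. The diagonal of the set $\Gamma/\Delta$ gives a map $Y_{h\Delta}\to\mathcal Q_\Gamma(Y)$. Its composite with $\ell$ is the completion map, which is onto on $\pi_{2m}$. By (4), there are two kinds of generators to check.

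On a diagonal class, (8) has the form $q_{M'}(x^m)$, which vanishes by (7).

The other generators come from $(Y\otimes Y)_{h(\Gamma\rtimes\Sigma_2)}$. The four-point set $(\Gamma/\Delta)^2$ has two orbits, with stabilizers $(\mathbb Z/2)^2$ and $\mathbb Z/4$. So these generators are framed manifolds $M'$ mapping to $B(\mathbb Z/2)^2$ or to $B\mathbb Z/4$. On them, (8) evaluates the external Steenrod square of $s^m$. This class is $w^m$, where $w$ is the second Stiefel–Whitney class of the standard plane representation of $C\wr\Sigma_2$.

On $(\mathbb Z/2)^2$ the representation splits, so $w=xy$ and (7) applies. On $\mathbb Z/4$ the class $w$ is the reduction of an integral torsion class, so $w^m$ vanishes on the oriented manifold $M'$. ∎

### 4.4. Proof of Theorem C

We may assume $M$ is connected. By Lemma 5 we may suspend $E$, and so assume $E=\Sigma^\infty K$ for a family $K$ of pointed finite complexes. The cofibre of the diagonal $K\to K\wedge K$, with the swap action, gives a family of perfect $C$-spectra. By Lemma 5 and Proposition 6,
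$$\kappa(M,E)=\kappa(M,E^{\otimes2}).$$
Iterating, $\kappa(M,E)=\kappa(M,E^{\otimes j})$ for a power of two $j>2m$.

The external power $E^{\boxtimes j}$ defines a $\Sigma_j$-invariant homomorphism $\kappa:\pi^s_{2m}(M^j_+)\to\mathbb Z/2$. We must evaluate it on the diagonal class. Use the $\Sigma_j$-equivariant splitting
$$\pi^s_{2m}(M^j_+)=\bigoplus_{I\subset\{1,\dots,j\}}\pi^s_{2m}(M^{\wedge I}).$$
The contribution of a summand depends only on $|I|$. The terms with $0<|I|<j$ cancel because $\binom j{|I|}$ is even. The summand with $|I|=j$ is zero because $M^{\wedge j}$ is $(j-1)$-connected. The term $I=\emptyset$ is $\kappa$ of a constant family. By additivity it is a multiple of $\kappa(M,\mathbb S)=0$. ∎

## 5. Proof of Theorem A

The Lagrangian $L$ is a homotopy sphere [A2, Kr]. By the cut-and-paste lemma of [EKS, §2.4], for suitable orientations $L\,\#\,(-\Sigma)$ has a Lagrangian embedding in $T^*S^n$. So we may assume $\Sigma=S^n$.

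### 5.1. A framed filling

Choose a generating function as in (GF). Its spherical fibration lies in $R_n$, so by Theorem B it comes from a vector bundle. Add a family of quadratic forms to make it stably trivial.

By (K), the tube bundle is now zero in $\pi_n\mathcal P^+$. The map $\mathcal P\to\mathcal P^+$ is an isomorphism on framed bordism. So, after finitely many stabilizations, the bundle extends to a smooth family $B\to\mathcal P^r_{k,N}$. Here $B$ is a compact connected framed $(n+1)$-manifold with $\partial B=S^n$, and the framing extends to $\hat B=B\cup D^{n+1}$. We take $N$ even.

Cut the fibres off along a low horizontal hyperplane, and close up the horizontal directions into a large flat torus. This gives a bundle $Z\to B$ of compact cobordisms, with fibrewise boundary $\partial_-Z\sqcup\partial_+Z$. Its fibres have codimension zero in $(S^1)^{N-1}\times\mathbb R$.

The family $E=\Sigma^\infty(Z/\partial_-Z)$, formed fibrewise, consists of wedges of $k$-spheres. It is trivial over $\partial B$, so we extend it to $\hat B$.

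Over $\partial B$, the bundle is a stack $Z_1\cup\dots\cup Z_r$ of cobordism bundles, each with the fibrewise relative homology of one $k$-handle. On $Z_1$ we have a function generating $L$. Each other $Z_i$ comes from an added handle, and carries a function with one nondegenerate critical point per fibre. Together these give a function $f$ with $Z_i=f^{-1}[c_{i-1},c_i]$, where the $c_i$ are fibrewise regular values.

Extend $f$ to a function $Z\to[c_0,c_r]$ over all of $B$. We require $f^{-1}(c_0)=\partial_-Z$ and $f^{-1}(c_r)=\partial_+Z$ to be fibrewise regular levels, and all data to be products over a collar of $\partial B$. By multijet transversality we may also arrange:

1. The fibrewise gradient $\nabla f:Z\to\mathbb R^N$ is transverse to zero.
2. Its zero set $W$ maps injectively to $J^1B$ by $(b,z)\mapsto(b,\partial_bf,f)$.

For (2), a double point imposes $2N+n+2$ conditions on $Z\times_BZ$, which has dimension $2N+n+1$.

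The manifold $W$ is framed by $\nabla f$. Its boundary consists of $L$ and $r-1$ standard spheres. Take the connected sum of its components and drill out arcs joining its boundary components. The result is a framed manifold with boundary $L$ and with the same middle-dimensional forms as $W$. Thus $L\in bP_{n+1}$.

For even $n$ this group is zero [KM], and the proof is complete. Assume from now on that $n+1=2m$.

### 5.2. The surgery obstruction

**Proposition 7.** *The Arf invariant of $q_W$ is $\kappa(\hat B,E)$. If $m$ is even, the signature of $W$ equals that of the pairing on $H^m(X(E);\mathbb R)$.*

*Proof.* Let $Y=Z\times_BZ$, with swap involution $\tau$, and let $Y_\partial$ be its part over $\partial B$. Define
$$D(z,z')=f(z)-f(z'),\qquad A_0=(\partial_-Z\times_BZ)\cup(Z\times_B\partial_+Z).$$
Then $D\tau=-D$ and $\partial Y=A_0\cup\tau A_0\cup Y_\partial$.

A critical point of $D$ is a pair of points of $W$ with the same image in $T^*B$. By condition (2), the critical set at level zero is the diagonal copy of $W$.

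*Step 1: the local model.* Near the diagonal use flat coordinates $z=y+v$ and $z'=y-v$. Then
$$D=v\cdot g,\qquad g=\int_{-1}^1\nabla f(b,y+tv)\,dt ,$$
and $g$ is even in $v$. Let $w$ be the image of $(b,y)$ under a tubular retraction onto $W$. By condition (1), $(w,g,v)$ is a chart near $W$.

Put $\xi=(g+v)/2$ and $\xi'=(g-v)/2$. We obtain a neighbourhood $\mathcal N\cong W\times D^N\times D^N$ in which
$$D=|\xi|^2-|\xi'|^2,\qquad\tau(w,\xi,\xi')=(w,\xi',\xi).$$
Along $W$, this chart takes the equivariant framing of $Y$ to the product of the framing of $W$ with that of $\mathbb R^N\oplus\mathbb R^N$.

Choose a small $\epsilon>0$ such that $0$ is the only critical value in $[-\epsilon,\epsilon]$. Put
$$A_1=A_0\cup\{D\le-\epsilon\},\qquad A_2=\{D\le\epsilon\},\qquad A_3=Y .$$
Choose a descending gradient-like vector field that is reversed by $\tau$, linear in the chart, tangent to $Y_\partial$, and outward along $A_0$. Shrink $\mathcal N$ so that it lies in $\{|D|<\epsilon\}$ and no trajectory leaves it and returns.

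Morse–Bott theory gives a homotopy equivalence
$$\pi:A_2/A_1\to W_+\wedge S^N,\tag{9}$$
and likewise over $\partial B$. It records $(w,\xi')$ at the first point where a trajectory meets $\mathcal N$, and sends all other points to the base point.

*Step 2: the boundary.* We claim that, over $\partial B$, each pair $(A_j,A_i)$ has cohomology only in degrees $N$ and $N+n$. This is where we use that $L$ is embedded.

For $(A_2,A_1)$ the claim follows from (9), since $\partial W$ is a union of homotopy spheres.

For $(A_3,A_2)$, let $A'\subset Y_\partial$ be the union of the blocks $Z_i\times_{S^n}Z_j$ with $i\le j$. Critical points in a block with $i<j$ have $D<0$, and those with $i>j$ have $D>\epsilon$. Critical points with $i=j$ lie on the diagonal, because each $f|_{Z_i}$ generates an embedded Lagrangian. So $A'$ and $A_2\cap Y_\partial$ contain the same critical points, all in their interiors.

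Take a descending gradient-like field on $Y_\partial$ equal to $(-\nabla f,\nabla f)$ near the walls of the blocks. Its flow deforms both sets onto their intersection. We may therefore replace $A_2\cap Y_\partial$ by $A'$.

Fibrewise, $Y_\partial/A'$ is filtered with quotients $(Z_i/\partial_-Z_i)\wedge(Z_j/\partial_+Z_j)$ for $i>j$. These have homology only in degree $k+(N-k)=N$. The claim for $(A_3,A_2)$ follows because the base is $S^n$.

The pair $(A_1,A_0)$ is Lefschetz dual to $(A_3,A_2)$ through $\tau$, in dimension $2N+n$. The remaining pairs follow from exact sequences.

*Step 3: comparison.* Put
$$X_{ij}=\Sigma^{-N}\Sigma^\infty\,A_j/\big(A_i\cup(A_j\cap Y_\partial)\big).$$
Since $0<m-1<m<n$, Step 2 gives $H^m(X_{ij})=H^{N+m}(A_j,A_i)$. Apply Lefschetz duality to the manifold with corners $\overline{A_j- A_i}$. It shows that
$$H^m(X_{ij})\times H^m(X_{3-j,\,3-i})\to\mathbb F,\qquad(a,a')\mapsto(a\cup\tau^*a')[Y],\tag{10}$$
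is perfect for $\mathbb F=\mathbb F_2$ or $\mathbb R$. These pairings are compatible with restriction.

Compose the equivariant stable Pontryagin–Thom map $S^{2m}\wedge S^N\wedge S^N\to Y/\partial Y$ with $y\mapsto(y,\tau y)$. This defines structures on $X_{03}$ and on $X_{12}$; for the latter, first collapse $\{|D|\ge\epsilon\}$. Their pairings are those of (10). They have the same image in $\mathcal Q(X_{13})$, because there the map $y\mapsto(y,\tau y)$ is already trivial on $\{|D|\ge\epsilon\}$.

By Lemma 4, applied with $X''=X_{02}$, the two structures have the same Arf invariant and, for $m$ even, the same signature.

*Step 4: identification.* We will twice use that the swap of $S^N\wedge S^N$ is equivariantly homotopic to the identity, which holds because $N$ is even.

In (9), both $\pi(y)$ and $\pi(\tau y)$ differ from the base point only if $y\in\mathcal N$. There the pair is $((w,\xi'),(w,\xi))$. So $\pi$ identifies the structure on $X_{12}$ with $\phi_W$.

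By fibrewise Atiyah duality, $E^\vee=\Sigma^{-N}\Sigma^\infty(Z/\partial_+Z)$ over $B$, with coevaluation induced by the diagonal of $Z$. Squaring and interchanging gives $(z,z')\mapsto((z,z'),(z',z))$. So collapsing the part over $D^{n+1}\subset\hat B$ defines a map $X(E)\to X_{03}$ that preserves structures. The collapsed part has homology only in degree zero, so this map is an isomorphism on $H^m$. ∎

### 5.3. End of the proof

By [KM], $L$ is standard if the surgery obstruction of its framed filling vanishes. That obstruction is the signature for $m$ even and the Arf invariant for $m$ odd.

*Suppose $m$ is even.* Let $\mathcal V=H_k(E;\mathbb R)$, a flat bundle on $\hat B$. By Proposition 7, the signature of $W$ is, up to sign, that of $H^m(\hat B;\operatorname{End}\mathcal V)$ with the form $\operatorname{tr}(ab)$.

Choose a metric on $\mathcal V$. The trace form is positive on symmetric endomorphisms and negative on skew ones. These subbundles are isomorphic to the flat bundles $\operatorname{Sym}^2\mathcal V$ and $\Lambda^2\mathcal V$, so their rational Pontryagin classes vanish. The same holds for the framed manifold $\hat B$. The twisted signature theorem [Me] expresses the signature as a characteristic number in these classes. Hence it is zero.

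*Suppose $m$ is odd.* If some closed framed $2m$-manifold has Kervaire invariant one, then $bP_{2m}=0$ [KM], and §5.1 already shows that $L$ is standard. Otherwise Proposition 7 and Theorem C give
$$\operatorname{Arf}(q_W)=\kappa(\hat B,E)=0 .$$

In every case $L$ is diffeomorphic to $S^n$. This proves Theorem A. The Corollary follows by applying it to the image of the zero section under a symplectomorphism. ∎
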